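# Morsifications and mutations: a proof of the Fomin–Pylyavskyy–Shustin–Thurston conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two real plane curve singularities have the same complex topological type if and only if the quivers of their real morsifications are mutation equivalent. The singularities may be reducible, and the morsifications are arbitrary.

## 1. Introduction

A *real morsification* of a real plane curve singularity is a real nodal deformation $C_t=\{f_t=0\}$ in which all critical points of $f_t$ are real and nondegenerate, and all saddles lie on $C_t$. Its real locus $D$ is called a *divide*, and it determines a quiver $Q(D)$. We prove the main conjecture of Fomin, Pylyavskyy, Shustin and Thurston [FPST, Conjecture 5.5].

**Main Theorem.** *Given real morsifications of two real isolated plane curve singularities, the following are equivalent:*

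(i) *the singularities have the same complex topological type;*

(ii) *the two quivers are mutation equivalent.*

**Previous results.** Both implications were open.

- The A'Campo–Gusein-Zade diagram determines the topological type [BK], [LS, Theorem 3]. So does the unmutated quiver [FPST, Theorem 4.4].
- The conjecture is proved for simple singularities in [FPST]. That paper also proves (ii)⇒(i) with mutations replaced by moves of plabic graphs. It proves (i)⇒(ii) assuming that the divides are *malleable* and that the associated braids are positively isotopic.
- Casals [C] proved that the mutation class of a malleable divide determines the integral monodromy module. He deduced (ii)⇒(i) for irreducible singularities with malleable divides, and also treated Milnor numbers at most 16. For reducible singularities this module does not in general determine the type [DM].

We make no malleability assumption, and we do not prove malleability. The Main Theorem follows from two new results about the brick quiver $Q(\beta)$ of a positive braid word $\beta$. The terms are defined in §2.

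**Theorem A.** *For every real morsification, $Q(D)$ is mutation equivalent to $Q(\beta)$, where $\beta$ is any standard braid of the singularity.*

**Theorem B.** *Let $\beta,\beta'$ be positive braids, each divisible by the full twist. If $Q(\beta)$ and $Q(\beta')$ are mutation equivalent, then a homeomorphism of $S^3$ carries the closure of $\beta$ to the closure of $\beta'$.*

**Method.** The starting point is an idea of Leviant and Shustin. In a morsification, each pair of conjugate branches fuses into an annulus. This fixes the number of tangents in a given direction, and all of them are real if some line in that direction meets the curve only in real points [LS, Lemmas 5 and 13]. They verify this hypothesis for the morsifications they construct.

We use their count in the opposite direction. It bounds the width of the link, and thin position forces the bound to be attained. Hence *every* morsification has a totally real line section. This lets us encode $D$ by a closed chain of flags and recognize $Q(D)$ in a known cluster algebra.

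We also use Deodhar's stratification [De] and the two-sided words of [SW, GLSS]. The tori of §5 are related to the splicing charts of [GKSS]. Theorem B uses the mutation of curves introduced in [STW] and a theorem of Casals and Gao [CG].

## 2. Notation and standard facts

Let $(C,0)$ have multiplicity $m$, Milnor number $\mu$, and $\rho$ real branches. The case $\mu=1$ (a node, with a one-vertex quiver) is trivial, so assume $\mu>1$.

**Divides.** The *regions* of $D$ are the components of its complement that avoid the boundary of the real Milnor disc. Colour them $\oplus,\ominus$ by the sign of $f_t$. The vertices of $Q(D)$ are the regions and the nodes $\bullet$. There is one arrow $\oplus\to\ominus$ for each edge of $D$ between two regions. There is one arrow $\bullet\to\oplus$ or $\ominus\to\bullet$ for each corner of a region. We use the following facts; see [AC, LS, FPST].

- **(D1)** The singular points of $C_t$ are the nodes of $D$. The normalization of $C_t$ consists of $\rho$ discs and some annuli.
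- **(D2)** $Q(D)$ is connected and has $\mu$ vertices. Its arrow multiplicities are, up to sign, the intersection numbers of a basis of $H_1$ of the Milnor fibre. In particular their greatest common divisor is 1.
- **(D3)** If the Milnor disc has radius $\epsilon$, the link $L$ of $C$ is isotopic to
$$L(D)=\{(p,v): p\in D,\ v\text{ tangent to }D\text{ at }p,\ |p|^2+|v|^2=\epsilon^2\}.$$

**Braids.** Write $\Delta=\Delta_m$ for the half twist. For a word $w$, let $\bar w$ be the reversed word and $w^*$ its image under $\sigma_i\mapsto\sigma_{m-i}$.

A *brick* in row $i$ of a positive word $\beta$ is an interval between consecutive letters $\sigma_i$. The vertices of $Q(\beta)$ are the bricks. Each brick has an arrow to the next brick of its row. Two interlacing bricks in adjacent rows are joined by an arrow from the right one to the left one. Braid relations and cyclic shifts preserve the mutation class of $Q(\beta)$ [FPST, SW]. Also $Q(\bar\beta)\cong Q(\beta)^{\rm op}$.

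If the line $x=0$ is not tangent to $C$, the points of $C$ over a small circle $|x|=\eta$ form a closed $m$-braid. By the Puiseux description [BrK, §§8.3–8.4], its conjugacy class depends only on the topological type, and it contains a braid $\Delta^2\beta_0$ with $\beta_0$ positive. We call any such representative a *standard braid*. Its closure is $L$, and it has $\mu$ bricks.

**Lemma 2.1** (Garside, Elrifai–Morton). *If two positive braids are conjugate and one is divisible by $\Delta$, then their words are related by braid relations and cyclic shifts.*

*Proof.* By [EM], repeated cycling raises the power of $\Delta$ dividing a braid to its maximum over the conjugacy class. Cycling a positive braid is a cyclic shift, so we may assume both braids are divisible by $\Delta$. By [EM] again, they are joined by a chain of positive braids divisible by $\Delta$, each obtained from the previous one by conjugation by a divisor $s$ of $\Delta$. Since $s$ left-divides the braid, this too is a cyclic shift. ∎

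## 3. A totally real line

**Lemma 3.1.** *No sphere $S\subset S^3$ transverse to $L$ meets the exterior of $L$ in an essential surface.*

*Proof.* The exterior is irreducible. Incompressible tori cut it into Seifert pieces over planar bases, one for each rupture divisor of the minimal resolution [EN]. The dual graph is a tree. Regular fibres are links of curve germs through $0$, so any two have positive linking number.

Suppose that the surface $P$ cut out by $S$ is essential. Isotope it to meet the tori minimally. Each component of $P$ in a piece is then isotopic to a vertical or a horizontal surface [Ha, §1.2].

Let $c$ be a curve in which $S$ meets a boundary torus $T$ of a piece. Its push-off in $T$ misses $S$, so it has linking number zero with $c$. This has two consequences.

First, $c$ is not a fibre. So all the components are horizontal, and therefore $P$ meets every torus and every piece.

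Second, $c$ is null-homologous on one side of $T$ in $S^3$. Indeed, $H_1(T)$ has a basis $\lambda_+,\lambda_-$ of classes bounding on the two sides, and $a\lambda_++b\lambda_-$ has self-linking $\pm ab$.

Now walk from piece to piece, crossing a torus whenever its curves are not null-homologous on the far side. We never cross back. We never leave the exterior, because meridians bound discs in the neighbourhood of $L$. So we reach a piece all of whose boundary curves bound outside it.

Cap off a horizontal component in that piece. The resulting 2-cycle in $S^3$ has nonzero intersection number with a fibre, which is impossible. ∎

Choose real orthogonal coordinates with $x=0$ not tangent to $C$. Take $\eta$ small and then $t$ small. The part of $C_t$ over $|x|\le\eta$ is an $m$-sheeted branched cover containing all nodes and vertical tangencies. After a slight rotation, the tangencies are simple and all these points have distinct $x$-coordinates. By (D1) and Riemann–Hurwitz there are exactly $m-\rho$ vertical tangencies.

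Call a real vertical tangency a *birth* if it is a local minimum of $x$ on $D$, and a *death* if it is a local maximum.

**Proposition 3.2.** *All vertical tangencies are real. There is a line $x=x_0$ meeting $D$ in $m$ distinct points, with all births on its left and all deaths on its right.*

*Proof.* The *width* of a link in Morse position is the sum of its numbers of intersections with regular level spheres, one between each two consecutive critical values. A position with $b$ maxima has width at most $2b^2$. Equality holds exactly in bridge position, where all minima lie below all maxima.

Wu [Wu, Theorem 1], extending Thompson [Th], proved that a position of minimal width either is a bridge position or has an essential level surface. By Lemma 3.1, the first alternative holds for $L$.

Schubert's formulas for torus knots and cables [Sch] show that the bridge number of the knot of a branch is its multiplicity. So every Morse position of $L$ has at least $m$ maxima. Hence every Morse position of $L$ has width at least $2m^2$.

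Use $x$ as the height function in (D3). On $L(D)$ it has two critical points over each real vertical tangency, and one at each of the $2\rho$ endpoints of $D$. This gives at most $2m$ critical points. After a small perturbation separating the critical values, the width is at most $2m^2$.

Equality must hold. Thus all $m-\rho$ tangencies are real, and $L(D)$ is in $m$-bridge position. A bridge sphere gives the required line. ∎

## 4. The braid of a divide

Scan $D$ from $x=-\eta$ to $x=\eta$. The *events* are nodes, births and deaths. Between events there are $k$ real strands, numbered from below, and gaps numbered $0,\dots,k$. We regard the braid group on $k$ strands as acting on the middle $k$ of the $m$ strands. Put
$$c=c_{k,i}=(\sigma_{i-1}\cdots\sigma_1)(\sigma_{i+1}\cdots\sigma_{k-1}).$$
This braid moves strands $i,i+1$ to positions $1,k$. Comparing permutations and lengths gives
$$\Delta_k=c\,\Delta_{k-2}\,(\bar c\,\sigma_i)^*. \tag{1}$$

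Assign a word to each event involving strands $i,i+1$ out of $k$:

- $\sigma_i$ to a node;
- $\bar c\,\sigma_i$ to a birth;
- $\sigma_i c$ to a death.

Let $u$ be the product of these words from left to right. Let $\Delta_-$ and $\Delta_+$ be the half twists on the real strands at $x=-\eta$ and $x=\eta$.

**Proposition 4.1.** *The positive word $\gamma_D=\Delta_-\,u\,\Delta_+\,\bar u^*$ is conjugate to $\Delta\beta\Delta$, where $\beta$ is a standard braid.*

*Proof.* For generic real $x\ge x_0$, let $b_x$ be the monodromy of a thin counterclockwise loop based at $x$ around the events to its right. Let $u_x$ be the word of those events. We show by induction from the right that $b_x$ is supported in a thin neighbourhood of the real $y$-axis, so that it is a braid on the $k$ real points, and that
$$b_x\Delta_k=u_x\Delta_+\bar u_x^*. \tag{2}$$
This is clear after the last event. Transport between events can be chosen to preserve the real axis. Let $b'$ be the braid just to the right of an event.

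At a node, $b_x=\sigma_ib'\sigma_i$, and (2) follows.

At a death, the loop passes the branch point once below and once above. Each passage turns the dying pair counterclockwise through a right angle. In between, $b'$ acts along the real axis, which runs between the two points of the pair.

To write this as a word, move the upper point to the far left and the lower point to the far right, apply $b'$, and move them back. The first quarter turn followed by the outward motion is $\sigma_ic$. The return followed by the second quarter turn is $c^{-1}$. So $b_x=\sigma_ic\,b'c^{-1}$, and (2) follows from (1).

Write $u=u_Lu_R$, split at $x_0$, and let $b_L,b_R$ be the monodromies around the two sides. Apply (2) after the substitution $x\mapsto-x$, and conjugate by $\Delta$. This gives $\Delta b_L=\bar u_L^*\Delta_-u_L$. Hence
$$\Delta b_Lb_R\Delta=\bar u_L^*\Delta_-\,u\,\Delta_+\bar u_R^*,$$
which is a cyclic shift of $\gamma_D$. By Proposition 3.2 and (D1), there are no non-real branch points or nodes. So $b_Lb_R$ is conjugate to $\beta$. ∎

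## 5. Cluster tori from chains of flags

Let $G=GL_m(\mathbb C)$. Let $B$ and $B_-$ be its upper and lower triangular subgroups, and let $U\subset B$ be the unitriangular subgroup. Let $B_i(z)$ be the identity matrix with the block $\begin{pmatrix}z&-1\\1&0\end{pmatrix}$ in positions $i,i+1$. For a standard braid $\beta=\sigma_{i_1}\cdots\sigma_{i_\ell}$, put
$$X=\{z\in\mathbb C^\ell: B_{i_1}(z_1)\cdots B_{i_\ell}(z_\ell)\in B_-B\}.$$

By Shen and Weng [SW] (see [CGSS, §4.7] for this formulation), $\mathbb C[X]$ is a cluster algebra with invertible frozen variables. Its $j$-th initial variable is the leading $i_j\times i_j$ minor of $B_{i_1}(z_1)\cdots B_{i_j}(z_j)$. The mutable part of its initial quiver is $Q(\beta)$.

Cluster variables are irreducible, and the units are the nonzero scalar multiples of frozen Laurent monomials [GLS]. Since $X$ is a principal open subset of affine space, $\mathbb C[X]$ is factorial. Thus the complement of each cluster torus consists of $\mu$ prime divisors $\{x_j=0\}$.

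**Lemma 5.1.** *Let $T$ be a cluster torus. Let $T'\subset X$ be an open subset isomorphic to a torus and disjoint from $\{x_j=0\}$ for all $j\ne k$. Then $T'$ is $T$ or its mutation at $k$.*

*Proof.* Let $T_0$ be the torus whose coordinates are all the variables of the seed except $x_k$. Inverting these variables gives the open set
$$X_k=\{x_kx_k'=P\}\subset T_0\times\mathbb C^2,$$
where $P$ is the exchange binomial. This follows from the Laurent phenomenon and the equality of the upper and lower bounds in rank one [BFZ, §4]. Since $x_k$ is prime, $P$ is irreducible.

The projection $T'\to T_0$ is a dominant map of tori, hence a translate of a surjective homomorphism. Its fibres are therefore nonempty disjoint unions of copies of $\mathbb C^*$.

Over $P\ne0$ the fibres of $X_k$ are $\mathbb C^*$, so $T'$ contains them. Since $T'$ is affine, $X_k\setminus T'$ has pure codimension one. It is thus a union of some of the two divisors $\{x_k=0\}$ and $\{x_k'=0\}$.

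Over $P=0$ the fibres of $X_k$ are pairs of crossing lines. So exactly one of the two divisors is removed. ∎

For a positive word $\gamma$ of length $r$, let $Z(\gamma)$ be the space of closed chains of flags $F_0,\dots,F_r=F_0$, together with a lift of $F_0$ to $G/U$. Consecutive flags are required to be in the relative position given by the corresponding letter.

Lifts are transported along a chain by $gU\mapsto gB_i(z)U$. So cyclic shifts induce $G$-equivariant isomorphisms of these spaces. Braid relations do too, and they change only the flags inside the affected subword.

We have $Z(\Delta\beta\Delta)\cong G\times X$. Indeed, the first $\Delta$ gives two opposite flags, one with a lift, and $G$ acts simply transitively on such pairs. The letters of $\beta$ give the coordinates $z$. The last $\Delta$ can be filled in, uniquely, exactly when $z\in X$.

Now let $\gamma$ be any positive conjugate of $\Delta\beta\Delta$. Fix a sequence of moves as in Lemma 2.1. It identifies $Z(\gamma)/G$ with $X$.

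A *ladder* is a sequence $I_0\subset\dots\subset I_r$ of integer intervals of lengths $0,\dots,r$. Index the flags modulo $r$. Let $w_j\in S_m$ be the relative position of the flags at the two ends of $I_j$. The sequences $(w_j)$ stratify the irreducible variety $X$.

**Proposition 5.2.** *The open stratum of every ladder is a cluster torus.*

*Proof.* *It is a torus.* Let $Y\subset Z(\gamma)$ be the locus where the flag at $I_0$ and its lift are standard. Then $Y\to X$ is a principal $U$-bundle, and $\dim Y=r-\dim U$.

At each step of the ladder, the new flag ranges over an affine line. Let $w$ be the old position, and let $w'$ be its product with the relevant simple reflection on the relevant side.

- If $w'>w$, the new position is always $w'$ (an *ascent*).
- Otherwise one point of the line gives $w'$ (a *descent*), and all other points give $w$ (a *stay*).

The chain closes exactly when the final position is the identity. Thus a nonempty stratum of $Y$ with $a$ ascents and $s$ stays is $\mathbb C^a\times(\mathbb C^*)^s$, and $2a+s=r$. In particular, all strata are irreducible.

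For the open stratum, $a=\dim U$. Its projection to $(\mathbb C^*)^s$ is constant on $U$-orbits. These orbits are open in the fibres $\mathbb C^a$, so each fibre is one orbit. The open stratum of $X$ therefore maps bijectively, hence isomorphically, onto $(\mathbb C^*)^s$.

*It is a cluster torus.* For $\Delta\beta\Delta$ and the ladder $I_j=[0,j]$, we obtain the initial cluster torus. Consider two moves:

(a) interchange a left step and an adjacent right step;

(b) apply a braid relation to consecutive right steps.

Let $T,T'$ be the open strata before and after a move. Let $O$ be the open set on which all unaffected positions are generic. Then $T'\subset O$.

The set $O\setminus T$ contains at most one stratum of the old ladder. For (a) and for a commutation relation, the one affected position has at most two values. For the three-term relation, at most two subwords of $s_is_js_i$ have any given product.

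So $O\setminus T$ is empty or irreducible, and $T'$ meets at most one of the divisors of $X\setminus T$. By Lemma 5.1, if $T$ is a cluster torus then so is $T'$.

It remains to connect all ladders. The first step may be regarded as a left or a right step, by moving $I_0$. The same holds for the last step, by moving $I_r$. Neither change affects the strata. Together with (a), these changes turn any ladder into one with only right steps, and they shift the starting point of such a ladder. With (b), we can then follow the chosen sequence of moves from $\Delta\beta\Delta$ to $\gamma$. ∎

## 6. Proof of Theorem A

Apply §5 to $\gamma_D$. Write $f\doteq g$ when $f$ and $g$ differ by a unit of $\mathbb C[X]$, or by the restriction of such a unit.

### 6.1. The ladder of the divide

Let $J$ be the antidiagonal permutation matrix. Encode the lifted end flags $g'U,gU$ of an interval by $M=Jg'^{-1}g$. This matrix is defined up to lower unitriangular factors on the left and upper unitriangular factors on the right. Initially $M=J$.

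A right step across $\sigma_i$ is the *column step* $M\mapsto MB_i(z)$. A left step across $\sigma_i^*$ is the *row step* $M\mapsto B_i(z)^TM$.

Start at the beginning of $\Delta_-$ and cross it by column steps. Then treat the events in order.

- At a node in gap $i$, take column step $i$ and then row step $i$ if $i$ is odd. Use the opposite order if $i$ is even.
- At a birth, take the column steps of $\bar c$, the row steps of $\bar c$, column step $i$, and row step $i$.
- At a death, take the steps of a birth in reverse order.

Finish by crossing $\Delta_+$ with column steps. Let $T_D$ be the cluster torus of this ladder.

At a slice with $k$ real strands, let $N$ be the central $k\times k$ block of $M$. By Proposition 3.2, either all letters already crossed or all remaining letters involve only the middle $k$ strands. So $M$ is block antitriangular, with antidiagonal blocks $N$ and $m-k$ scalars. These scalars and $\det N$ are units on $X$.

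Let $d_i$ be the leading $i\times i$ minor of $N$, with $d_0=1$. It is a regular function on $X$. Let $p_i$ be the minor obtained from $d_i$ by replacing column $i$ with column $i+1$. Define $q_i$ in the same way using rows. Where $d_i=0$, both are independent of the unitriangular factors, and the Desnanot–Jacobi identity gives
$$p_iq_i=-d_{i-1}d_{i+1}. \tag{3}$$

**Single steps.** Column step $i$ acts by
$$d_i\mapsto zd_i+p_i,\qquad p_i\mapsto-d_i, \tag{4}$$
and fixes $d_j,q_j$ for $j\ne i$. For a row step, interchange $p$ and $q$.

**Births.** Let the new strands be $i,i+1$. Put $j=i-1$, and use primes for the new block.

Before the birth, the first row and the first column of the enlarged block each have one nonzero entry, in the last place. Call these units $\varepsilon,\varepsilon'$. Performing the steps shows that $N'$ arises from $N$ by sign changes and by inserting two rows and two columns in positions $i,i+1$. Row $i+1$ has the single nonzero entry $\pm\varepsilon$, in column $i$. Column $i+1$ has the single nonzero entry $\pm\varepsilon'$, in row $i$.

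Expanding along this row and column shows that every old gap other than $j$ keeps its $d,p,q$ up to units. It also gives
$$d'_j\doteq d'_{j+2}\doteq p'_i\doteq q'_i\doteq d_j. \tag{5}$$
Just before the final row step, the $i$-th leading minor is also $\doteq d_j$.

Suppose $d_j=0$ and $d_{j-1}\ne0$. The Schur complement of the leading $(j-1)$-block of $N'$ begins
$$\begin{pmatrix}0&a&0&\pm p_j/d_{j-1}\\ b&*&\pm\varepsilon'&*\\ 0&\pm\varepsilon&0&0\end{pmatrix}.$$
The two steps numbered $j$ add arbitrary multiples of $\varepsilon,\varepsilon'$ to $a,b$. We have $p'_j=d_{j-1}a$, $d'_i=-d_{j-1}ab$ and $p'_{j+2}=\pm\varepsilon bp_j$. Together with the transposed calculation, this gives
$$p'_jp'_{j+2}\doteq p_jd'_i,\qquad q'_jq'_{j+2}\doteq q_jd'_i. \tag{6}$$

**Deaths.** Up to signs and unitriangular factors, the inverse of a step is a step of the same kind. So the same identities hold at a death, read from right to left.

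### 6.2. The cluster variables

By (4) and (5), the minors $d_i$ of all gaps in one component $R$ of the complement of $D$ agree up to units. Call this function $A_R$. It is a unit if $R$ is not a region, since $R$ then contains gap $0$, gap $k$, or a gap at $x=\pm\eta$.

For a node $n$ in gap $i$, let $A_n$ be the value of $d_i$ between its two steps. We now have a function $A_v$ for each vertex $v$ of $Q(D)$.

**Lemma 6.1.** *There is a point of $X$ at which no $A_v$ vanishes. For each $v$, there is a point at which $A_v$ alone vanishes.*

*Proof.* We prove the second statement; the first is the same with no zeros prescribed.

Choose the parameters from left to right up to $x_0$, so that a leading minor vanishes exactly when it represents $A_v$. Two such minors never have adjacent indices.

Each new minor is created by a step (4). If the old minor is nonzero, the new value can be chosen freely. If the old minor is zero, the new one does not represent $A_v$, and we need it to be nonzero. At a node this follows from (3). At a birth the new minor is $-d_{j-1}ab$, and we choose $a,b\ne0$.

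Do the same from right to left down to $x_0$. An invertible matrix whose vanishing leading minors have pairwise nonadjacent indices $i\in I$ lies in $B_-(\prod_{i\in I}s_i)B$. So the two chains have matching relative positions at their ends. Translate one by an element of $G$ and glue. ∎

**Lemma 6.2.** *Up to units, the $A_v$ are the mutable variables of the seed of $T_D$.*

*Proof.* Consider the nonempty open set on which all $A_v$ are nonzero. Between events and inside nodes, the relative position is the longest element of the middle block. By (1), all steps of a birth are ascents except the last, which is a stay. Deaths are the reverse. So this open set is a single stratum, and it equals $T_D$.

By (4), the torus coordinate at a stay is the ratio of the new minor to the old one. Hence every unit on $T_D$ is a Laurent monomial in the $A_v$ times a unit on $X$.

The set $X\setminus T_D$ has $\mu$ components $\{x_j=0\}$. By Lemma 6.1, each of the $\mu$ functions $A_v$ vanishes on a component on which no other vanishes identically. After relabelling, $A_v\doteq x_v^{e_v}$ with $e_v\ge1$. The preceding paragraph forces $e_v=1$. ∎

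### 6.3. The quiver

Let $(b_{wv})$ be the skew-symmetric matrix of $Q(D)$.

**Lemma 6.3.** *At the generic point of $\{A_v=0\}$ we have $\prod_wA_w^{b_{wv}}\doteq1$.*

*Proof.* Suppose $v$ is a node. By (4), between its two steps $p_i$ and $q_i$ are, up to units and order, the functions of the components to its left and right. So (3) gives $A_{\rm left}A_{\rm right}\doteq A_{\rm above}A_{\rm below}$, as required.

Suppose $v$ is a region $R$. All its gaps have the same parity. Assume they are odd; otherwise interchange rows with columns and $p$ with $q$.

Let $\Pi$ be the product of the $p_i$ over the gaps of a vertical slice that lie in $R$. It equals 1 at both ends of the scan. Up to units, it changes as follows. If $R$ occupies two corners of a node, both contribute.

- *$R$ is left of a node $n$.* The first step is a column step, so $p_i=A_n$. This factor disappears, and $\Pi$ is multiplied by $A_n^{-1}$.
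- *$R$ is right of $n$.* The last step is a row step, so $q_i=-A_n$. By (3), the new factor is $A_SA_{S'}/A_n$, where $S,S'$ lie above and below $n$.
- *$R$ is above or below $n$.* The row step comes first and fixes $p_i$. The column step fixes $q_i$ and changes a neighbouring minor from $A_n$ to $A_S$, where $S$ lies right of $n$. By (3), $\Pi$ is multiplied by $A_S/A_n$.
- *A birth separates $R$ from $S$.* Then $\Pi$ is multiplied by $A_S$. This follows from (5) if $R$ is inside the fold, and from (6) if it is outside.
- *A death separates $R$ from $S$.* By symmetry, $\Pi$ is multiplied by $A_S^{-1}$.

Each corner of $R$ thus contributes $A_n^{-1}$. An edge separating $R$ from $S$ contributes $A_S$ at each local minimum of $x$ on the closed edge, and $A_S^{-1}$ at each interior local maximum. Its total contribution is $A_S$. Therefore
$$\prod_{\text{edges of }R}A_S\prod_{\text{corners of }R}A_n^{-1}\doteq1,$$
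which is the assertion. ∎

Let $(b'_{wv})$ be the mutable exchange matrix of the seed of $T_D$. Its exchange binomial at $v$ is a monomial times $1+\hat y_v$, where $\hat y_v\doteq\prod_wx_w^{b'_{wv}}$.

As in Lemma 5.1, the divisor $\{x_v=0\}$ projects dominantly onto the irreducible hypersurface $\{\hat y_v=-1\}\subset T_0$. A character of $T_0$ that is constant on this hypersurface is a power of $\hat y_v$. So Lemma 6.3 gives integers $\lambda_v$ with $b_{wv}=\lambda_vb'_{wv}$ for all $w$.

Both matrices are skew-symmetric and $Q(D)$ is connected, so all the $\lambda_v$ are equal. By (D2), their common value is $\pm1$. Hence $Q(D)$ is mutation equivalent to $Q(\beta)$ or to $Q(\bar\beta)$.

Complex conjugation preserves $C$ and reverses its braid word, so $\bar\beta$ is conjugate to $\beta$. By Lemma 2.1, $Q(\bar\beta)$ is mutation equivalent to $Q(\beta)$. This proves Theorem A. ∎

## 7. Proof of Theorem B

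### 7.1. Configurations of curves

Let $F$ be a compact connected oriented surface with nonempty boundary. A *configuration* $\mathcal C=(\alpha_v)$ is a tuple of isotopy classes of oriented simple closed curves on $F$. Its quiver has matrix $(\alpha_u\cdot\alpha_v)$. Reversing all the curves gives a configuration $-\mathcal C$ with the same quiver.

Let $\tau_k$ be the left Dehn twist about $\alpha_k$, so that $[\tau_k\alpha]=[\alpha]+(\alpha\cdot\alpha_k)[\alpha_k]$. *Mutation at $k$* reverses $\alpha_k$ and applies $\tau_k$ to each $\alpha_j$ with $\alpha_j\cdot\alpha_k>0$. It induces quiver mutation and commutes with $\mathcal C\mapsto-\mathcal C$.

Call $\mathcal C$ *admissible* if, in $\mathcal C$ and all its iterated mutations, the geometric intersection numbers equal the absolute values of the algebraic ones. Subconfigurations of admissible configurations are admissible. Mutating an admissible configuration twice at $k$ applies $\tau_k$ to all of it. A *model* is an admissible configuration forming a basis of $H_1(F;\mathbb Z)$.

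Let $\beta$ be a positive word using every generator, with $Q(\beta)$ connected. We use two results about its fibre surface $F_\beta$ and the configuration $\mathcal C_\beta$ of brick curves.

**(BLL)** [BLL, §§4–5]. The brick curves form a homology basis and cross once for each arrow of $Q(\beta)$. The surface $F_\beta$ is a neighbourhood of their union together with one disc for each bounded face of the plane quiver $Q(\beta)$. The boundary of each disc follows the orientations of the curves around that face. Number the bricks $1,\dots,n$ row by row, and from left to right within each row. Then $\tau_n\circ\dots\circ\tau_1$ is conjugate to the inverse of the monodromy of the closure of $\beta$.

**(CG)** [CG, Theorem 1.1 and §§2–3]. Every sequence of mutations of $\mathcal C_\beta$ can be carried out as follows. At each stage, twist in a thin annulus about $\alpha_k$. Then apply triple-point moves and remove bigons whose two strands are oppositely directed. The result is a system of simple curves in which all crossings of any two curves have the same sign. In particular, $\mathcal C_\beta$ is a model.

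### 7.2. A model remembers the link

Given a model, put its curves in minimal position and lift them by their tangent directions to the unit tangent bundle of $F$. Around the lift of each $\alpha_k$, take a thin annulus transverse to the fibres. Cut along it and reglue by $\tau_k$ in the direction of increasing angle. This is a Dehn surgery. Call the resulting manifold $E(F,\mathcal C)$, and mark the fibre slope on its boundary.

The result is independent of the minimal position. Indeed, shortening the curves to geodesics creates no crossings [HS], so two minimal positions are related by isotopy and triple-point moves. These lift to isotopies. The antipodal map on the fibres gives $E(F,-\mathcal C)\cong E(F,\mathcal C)$.

**Lemma 7.1.** *If $\mathcal C$ is obtained from $\mathcal C_\beta$ by mutations, then $E(F_\beta,\mathcal C)$ is the exterior of the closure of $\beta$, with its meridians marked.*

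*Proof.* First we check invariance under mutation. Near $\alpha_k$, measure angles from its direction. Its surgery annulus lies at angle $0$. Strands with $\alpha_j\cdot\alpha_k>0$ lie at angle $-\pi/2$, and the other strands lie at $\pi/2$.

Lower the annulus to angle $-\pi$. It passes through exactly the strands of the first kind, and sliding a strand through it applies $\tau_k$ to that strand. We obtain the surgery description of the twisted system. The remaining moves in (CG) never make two oriented tangents coincide, so they lift to isotopies.

It remains to treat $\mathcal C_\beta$. Since the curves form a basis, we can trivialize $TF_\beta$ so that each has rotation number zero. Their lifts are then graphs of real-valued angle functions $\theta_v$. At the crossing corresponding to an arrow $a:u\to v$, write
$$\theta_v-\theta_u\in(0,\pi)+2\pi\nu(a),\qquad \nu(a)\in\mathbb Z.$$
The turning-tangent theorem, applied to the disc of a face, gives $\sum\nu(a)=-1$ around that face.

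Every face contains exactly one arrow going to a lower-numbered row. The plane quiver with its faces filled in is simply connected. So, after adding multiples of $2\pi$ to the $\theta_v$, we have $\nu=-1$ on these arrows and $\nu=0$ on all others.

Now $0<\theta_v-\theta_u<2\pi$ at every crossing with $u<v$. Interpolate linearly from the $\theta_v$ to increasing constants in $(0,2\pi)$. The lifts remain disjoint and become horizontal. Hence $E$ is the mapping torus of $\tau_n\circ\dots\circ\tau_1$, and (BLL) applies. ∎

### 7.3. The quiver determines the model

Call a model $(F,\mathcal C)$ *universal* if, for every admissible $(F',\mathcal C')$ with the same labelled quiver, some orientation-preserving embedding $F\to F'$ carries $\mathcal C$ to $\pm\mathcal C'$. Call a quiver *determined* if it has a universal model.

If $(F',\mathcal C')$ is also a model, the embedding is a homology isomorphism. Its complement then consists of boundary collars. So all models of a determined quiver are homeomorphic up to sign, and all are universal.

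Being determined is invariant under mutation. To see this, mutate the target configuration, embed the universal model, mutate again, and undo the resulting Dehn twist.

**Lemma 7.2.** *Suppose $Q(\beta)$ is connected and determined, and $\beta$ ends in $\sigma_i$. Suppose $\beta$ contains $\sigma_i\sigma_j\sigma_i\sigma_j\sigma_i$ as a subsequence for each $j=i\pm1$ with $1\le j<m$. Then $Q(\beta\sigma_i)$ is determined.*

*Proof.* The new quiver is obtained by attaching a leaf to the last brick $v$ of row $i$.

In $Q(\beta)$, the neighbours of $v$ are the preceding brick $v^-$, if there is one, and at most one brick in each adjacent row. By the subsequence hypothesis, each neighbour $a$ in an adjacent row lies on a bounded face containing $v^-\to v\to a$. Thus the crossings cut $\alpha_v$ into arcs, all but one of which are sides of discs in (BLL).

Take an admissible configuration with quiver $Q(\beta\sigma_i)$. Embed $F_\beta$ so as to match the old curves, reversing all orientations if necessary. Remove innermost bigons to put the new curve in minimal position with all the old ones.

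The new curve now crosses their union exactly once, on $\alpha_v$. It cannot enter one of the discs, since it could not leave. So it crosses the one remaining arc, with the sign prescribed by the quiver.

A neighbourhood of all the curves and the old discs is therefore a surface with curves that does not depend on the given configuration. Its curves form a homology basis. In particular it embeds in $(F_{\beta\sigma_i},\pm\mathcal C_{\beta\sigma_i})$ by a homology isomorphism, so it is homeomorphic to that model. Hence it is a universal model. ∎

**Proposition 7.3.** *For every positive braid $\beta_0$, the quiver $Q(\beta_0\Delta^2)$ is determined.*

*Proof.* The half twist is an alternating product of $m$ factors, each the product of all odd or of all even generators. We may arrange this word to end in any chosen $\sigma_i$. Writing the final $\Delta^2$ with two such words, Lemma 7.2 passes from $\beta_0\Delta^2$ to $\beta_0\Delta^2\sigma_i=\beta_0\sigma_i\Delta^2$. So for each $m$ it suffices to treat $\Delta^2$.

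For $m=2$ there is a single curve.

For $m=3$, the word $\Delta^2=\sigma_1^2\sigma_2\sigma_1^2\sigma_2$ gives a star with three leaves. The neighbourhood of the curves is determined by the cyclic order of three crossings on the central curve. The two orders are exchanged by $\mathcal C\mapsto-\mathcal C$.

For $m\ge4$, use induction on $m$. Put $\delta_m=\sigma_1\cdots\sigma_{m-1}$. The quivers of $\delta_m^{m-1}$ and $\delta_{m-1}^{m}$ are isomorphic, being transposed triangulated grids. The second braid contains the full twist on $m-1$ strands. So $Q(\delta_m^{m-1})$ is determined.

Now $\delta_m^{m-1}=y\Delta$, where $y$ is the half twist on the first $m-1$ strands. Whenever $y$ contains $\sigma_i$, the alternating word for $\Delta$ makes Lemma 7.2 applicable to $y\Delta$, because $m\ge4$. The lemma replaces $y\Delta$ by $y\Delta\sigma_i=y\sigma_{m-i}\Delta$.

Apply it for $i=1,\dots,m-1$. At each stage the current $y$ contains $\sigma_i$, and at the end $y=\Delta$. ∎

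*Proof of Theorem B.* Mutate $\mathcal C_{\beta'}$ to a model with quiver $Q(\beta)$. By Proposition 7.3, this model is homeomorphic to $(F_\beta,\pm\mathcal C_\beta)$. By Lemma 7.1, the two link exteriors are homeomorphic by a map preserving meridians. This map extends to $S^3$. ∎

## 8. Proof of the Main Theorem

Singularities of the same topological type have a common standard braid. So Theorem A gives (i)⇒(ii).

Conversely, assume (ii). By Theorem A, the two standard braids have mutation equivalent quivers. Both are divisible by the full twist, so their links are equivalent by Theorem B. A curve in its Milnor ball is homeomorphic, as a pair, to the cone over its link. This gives (i). ∎
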